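\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\hh}{\mathfrak h}
\newcommand{\sC}{\mathsf C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title[Ballistic transport for Bloch electrons]{Ballistic transport for three-dimensional Bloch electrons in a weak magnetic field}
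\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an analytic periodic potential of any size on $\R^3$ in a constant magnetic field, near a regular Fermi level at which all cyclotron orbits are closed. For almost every such direction of the field and every sufficiently small field strength, we prove that the spectrum is purely absolutely continuous, that transport along the field is strongly ballistic, and that spreading across the field is bounded by a power of $\log t$. As the field tends to zero, the distribution of the asymptotic velocity converges to that of the orbit-averaged group velocity. Thus the closed-orbit picture of Lifshitz, Azbel' and Kaganov remains valid at infinite time. The proof uses an Aubry dual family, but requires neither reducibility nor localization.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Ballistic motion}
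Let $V$ be a real analytic function on $\R^3$, periodic with respect to a lattice $\Gamma$. For a unit vector $b$ and $B>0$, consider the operator
\begin{equation}\label{H}
H=\Pi^2+V,\qquad \Pi=-i\nabla-\mathbf A,\qquad \operatorname{curl}\mathbf A=Bb,
\end{equation}
on $L^2(\R^3)$. The displacement of the particle during time $t$ is
$$
\Delta X(t):=\int_0^t e^{isH}\,2\Pi\, e^{-isH}\,ds.
$$
It equals $e^{itH}Xe^{-itH}-X$ on states of finite energy and finite second moment. One says that $H$ has \emph{strong ballistic transport} on a bounded interval $\cI$ if $t^{-1}\Delta X(t)$ converges strongly on $\Ran\one_\cI(H)$ and the limit has trivial kernel there.

For $B=0$, the limit is the group velocity of Bloch waves \cite{AK}. Ge and Kachkovskiy \cite{GK}, building on \cite{K}, obtained strong ballistic transport for one-dimensional quasiperiodic operators from reducibility of the Schr\"odinger cocycle. For general one-dimensional absolutely continuous spectrum, see the recent preprint \cite{P}. In higher dimensions, there are time-averaged lower bounds for generic quasiperiodic potentials at high energy \cite{KPS} and directional results for periodic waveguides \cite{BDKMY}.

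\subsection{Crystals in a magnetic field}
The operator \eqref{H} is the classical source of quasiperiodicity in solid state physics. For a generic field, the magnetic translations do not commute and Floquet theory is unavailable. The semiclassical theory of metals \cite{LAK} predicts that the quasimomentum moves along the sections of the Fermi surface by planes orthogonal to $b$. The topology of these sections is the subject of Novikov's problem \cite{N}. If they are closed, the electron should stay near a field line and drift along it, with the group velocity averaged over its orbit.

The rigorous semiclassical theory provides quasimodes \cite{GRT}, effective Hamiltonians and asymptotics of the density of states \cite{HS,GMS}, and the dynamics for times of order $1/B$ \cite{PST}. These do not determine the spectral type or the limit $t\to\infty$ at fixed $B$. Each plane contains infinitely many inequivalent orbits, coupled by tunneling, and resonances between their Landau levels are dense. In two dimensions, tunneling between closed orbits leads to Harper's operator, whose spectrum can be singular. For rational flux in three dimensions, absolute continuity is known under a reflection symmetry \cite{FS}. We know of no published result that determines the spectral type or the long-time dynamics of a general three-dimensional crystal in a weak field of generic direction.

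Theorems \ref{main} and \ref{main2} answer both questions in the closed-orbit regime. There is no smallness assumption on $V$, no high energy assumption, and no arithmetic condition on $B$.

\subsection{Outline of the approach}
As in \cite{K,GK}, we pass to an Aubry dual family $L(k)$, for which time averaging becomes a diagonal truncation of the current operator. Our dual is the two-scale operator of \cite{GRT,GMS}. It acts on vector-valued functions on the reciprocal lattice, and its phase $k$ is the momentum along the field.

We do not prove localization for $L(k)$. Instead, Section 3 shows that dual wave packets stay within a polylogarithmic distance of their origin, and gives a weak Wegner estimate. The induction adapts the scheme of Bourgain, Goldstein and Schlag \cite{BGS}, based on Cartan's lemma. The use of a resonance-free annulus to bound transport comes from \cite{JL,Liu}; see also \cite{SS}.

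These two estimates suffice. Up to time $T$, one can replace $L(k)$ by a matrix of polylogarithmic size that depends polynomially on $k$. By B\'ezout's theorem, its eigenprojections have polylogarithmic total variation. In Section 4, this gives a power rate of convergence for the velocity, absolute continuity, and triviality of the kernel. Finite-volume eigenvalue branches were used to prove absolute continuity of a density of states in \cite{GS}.

The Fermi surface enters in Section 5, where we start the induction. Closed orbits give confinement at all polynomial scales in $B$. Averaging along the orbits shows that, for most $k$, quasimodes carry a non-zero current, and an almost orthogonality argument turns this into a Wegner estimate. The rate in Section 4 depends polynomially on $1/B$. Hence the asymptotic velocity is already determined at a time $B^{-C}$, where it can be computed.

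\section{Preliminaries and statements of the results}
\subsection{Fermi surfaces and cyclotron orbits}
Let $\LL$ be the reciprocal lattice, so that $V=\sum_{m\in\LL}v_me^{im\cdot x}$ with exponentially decaying $v_m$. On $\ell^2(\LL)$, let $M$ be multiplication by $m$, and write $V$ also for convolution with $(v_m)$. The Bloch Hamiltonian and the Fermi surface are
$$
\hh(\kappa)=|\kappa+M|^2+V,\qquad \cF_E=\{\kappa\in\R^3\colon E\in\sigma(\hh(\kappa))\}.
$$
We call $E_F$ \emph{regular} if $\cF=\cF_{E_F}$ is non-empty and contains no straight line, and, at each point of $\cF$, the eigenvalue $E_F$ is simple and its analytic branch $\eps(\kappa)$ has non-zero gradient. For a small interval $\cI\ni E_F$, each $\hh(\kappa)$ then has at most one eigenvalue $\eps(\kappa)$ in $\cI$. Denote its rank one projection by $P(\kappa)$.

Choose coordinates with $b=e_3$, and write $\kappa=(p,k)\in\R^2\times\R$ and $m=(m_\perp,m_3)$. A \emph{section} is the intersection of a Fermi surface with a plane $k=\mathrm{const}$. The direction $b$ is \emph{closed} if all connected components of all sections of $\cF$ are bounded. A bounded component without points of tangency is a periodic orbit of the flow $\dot\kappa=\nabla\eps\times b$, and we call it a \emph{regular orbit}. For $\kappa$ on such an orbit, let
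$$
\bar u(\kappa)=\text{the time average of }\,b\cdot\nabla\eps\,\text{ over the orbit}.
$$
A closed direction is \emph{generic} if the following hold.
\begin{enumerate}
\item[(G1)] $|m\cdot b|\ge c|m|^{-3}$ for some $c>0$ and all $m\in\LL\setminus\{0\}$.
\item[(G2)] Each plane orthogonal to $b$ is tangent to $\cF$ in at most one point.
\item[(G3)] There is no regular orbit in $\cF$ such that $\bar u=0$ on all nearby orbits in $\cF$.
\end{enumerate}
\begin{prop}\label{generic}
If $E_F$ is regular, then almost every closed direction is generic.
\end{prop}
The proof is in the Appendix.

\subsection{Statements of the results}
\begin{theorem}\label{main}
Let $E_F$ be regular and let $b$ be a generic closed direction. There exist an open interval $\cI\ni E_F$ and $B_0>0$ such that the following hold for every $0<B<B_0$.
\begin{enumerate}
\item The spectrum of $H$ in $\cI$ is purely absolutely continuous.
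\item There is a bounded self-adjoint operator $Q$ on $\Ran\one_\cI(H)$, commuting with $H$, such that $\ker Q=\{0\}$ and
$$
\lim_{t\to+\infty}t^{-1}\Delta X(t)\psi=(Q\psi)\,b\qquad\text{for all }\psi\in\Ran\one_\cI(H).
$$
\item For every compact interval $\cJ\subset\cI$ and all $t\ge0$,
$$
\|(b\times\Delta X(t))\,\one_\cJ(H)\|\le C_\cJ\big(B^{-1}+\log(2+t)\big)^{C_*},
$$
where $C_*$ is an absolute constant and $C_\cJ$ does not depend on $B$.
\end{enumerate}
\end{theorem}
Let $\tau$ denote the trace per unit volume. The second result identifies the velocity.
\begin{theorem}\label{main2}
In the setting of Theorem \ref{main}, for all $f\in C_c(\cI)$ and $g\in C(\R)$,
$$
\lim_{B\to0}\tau\big(f(H)g(Q)\big)=\frac1{(2\pi)^3}\int_{\R^3/\LL}f(\eps(\kappa))\,g(\bar u(\kappa))\,d\kappa.
$$
The integrand is taken to be zero where $\hh(\kappa)$ has no eigenvalue in $\cI$.
\end{theorem}

\subsection{Applications and limitations}
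\begin{enumerate}
\item If $\cF$ consists of compact pockets, all directions are closed, and the theorems hold for almost every $b$. This is the case for \emph{every} $V$ when $E_F$ is slightly above the bottom of the spectrum of $-\Delta+V$, since that band minimum is simple and non-degenerate \cite{KS}. For other Fermi surfaces, we allow any genus, separatrices, and degenerate extremal orbits.
\item The Drude tensor $\tau(f(H)Q^2)\,b\otimes b$ has rank at most one at fixed $B$. Taking $g(x)=x^2$ shows that it converges to its semiclassical value. Taking $g=1$ shows that the spectrum meets any given open subinterval of $\cI$ once $B$ is small.
\item We do not treat open orbits or band crossings on the Fermi surface. We also do not claim that the spectrum fills $\cI$.
\end{enumerate}

\subsection{The dual family}
From now on, $h=1/B$ is large. The constants $C,c$ may depend on $V$, $E_F$, $b$ and fixed cutoff functions, but not on $B$, $k$, the energy, or the scales.

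The magnetic translations $U_\theta$ commute with $\Pi$ and send $V$ to $V(\cdot+\theta)$. The direct integral of $U_\theta HU_\theta^{-1}$ over a cell of $\Gamma$ is an infinite multiple of $H$. Under the expansion $\Psi(\theta,x)=\sum_me^{im\cdot(x+\theta)}\psi_m(x)$, the operator $\Pi$ becomes $\Pi+M$, and the potential becomes a convolution. By the Stone--von Neumann theorem, $\Pi$ itself is a multiple of the direct integral of $(\hat p_1,\hat p_2,k)$, where $\hat p_1,\hat p_2$ act irreducibly on $L^2(\R)$ and $[\hat p_1,\hat p_2]=iB$. Thus, up to multiplicity, $(H,\Pi)$ is unitarily equivalent to the direct integral over $k\in\R$ of
$$
L(k)=D(k)+V,\qquad \Pi(k)=(\hat p+M_\perp,\,k+M_3)
$$
on $\ell^2(\LL)\otimes L^2(\R)$, where
$$
D(k)=(k+M_3)^2+\Lambda,\qquad\Lambda=|\hat p+M_\perp|^2.
$$
It suffices to prove Theorem \ref{main} for this direct integral. In particular, null sets of $k$ can be ignored.

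Let $\chi_m$ be the projection onto the site $m$, and let $\chi_{\le R}$, $\chi_{>R}$ project onto the sites with $|m|\le R$, $|m|>R$. On each site, $\Lambda$ has simple eigenvalues $B(2n+1)$. The family is \emph{covariant}: a lattice shift by $l$, combined with a translation of $\hat p$, takes $L(k)$, $\Pi(k)$, $\chi_{m+l}$ to $L(k+l_3)$, $\Pi(k+l_3)$, $\chi_m$. Compression by $\chi_0$ corresponds to averaging over $\theta$, and a Landau level has density $B/2\pi$. Hence, if $Y$ is represented by the family $Y(k)$, then
\begin{equation}\label{trace}
\tau(Y)=\frac B{4\pi^2}\int_\R\Tr\big(\chi_0Y(k)\chi_0\big)\,dk.
\end{equation}

\begin{lemma}\label{weights}
There exist $\gamma,C_V>0$ such that $\|e^\phi Ve^{-\phi}\|\le C_V$ for every bounded real $\phi=\phi(M,\sqrt\Lambda)$ that is $\gamma$-Lipschitz in both arguments.
\end{lemma}
\begin{proof}
Consider the block of $V$ from $m$ to $m+l$. At the cost of a factor $e^{\gamma|l|}$, we can freeze the first argument of $\phi$. The oscillators at the two sites are conjugate by $e^{iY}$, where $Y=\pm B^{-1}l_\perp\wedge(\hat p+m_\perp)$. Put $r_n=\sqrt{B(2n+1)}$. In the oscillator basis, $Y$ is tridiagonal with $|Y_{n,n+1}|\le|l|r_{n+1}/B$, while $r_{n+1}-r_n\le2B/r_{n+1}$. Thus $\|e^\phi Ye^{-\phi}-Y\|\le C\gamma|l|$, and $\|e^\phi e^{iY}e^{-\phi}\|\le e^{C\gamma|l|}$. For small $\gamma$, this is summable against $|v_l|$.
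\end{proof}

We take $\cI\subset(E_F-1,E_F+1)$. Fix $a$ such that $a^2\ge|E_F|+4C_V+5$ and the ball of radius $a$ contains a cell of $\LL$. Define the covariant projections
$$
\Xi_m=\chi_m\one(|k+m_3|\le a,\ \Lambda\le a^2),\qquad\Xi=\sum_m\Xi_m.
$$
Each $\Xi_m$ has rank at most $Ch$, and $D\ge a^2$ on $\Ran(1-\Xi)$. Inverting $D-z$ on that subspace, we obtain, for $\operatorname{Re}z\in\cI$ and $\phi$ as in Lemma \ref{weights},
\begin{equation}\label{agmon}
\|e^\phi u\|\le\|e^\phi(L-z)u\|+2\|e^\phi\Xi u\|.
\end{equation}
Also, $\Xi u=0$ implies $\<u,Lu\>\ge(a^2-C_V)\|u\|^2$, which is impossible for $0\ne u\in\Ran\one_\cI(L)$. Therefore
\begin{equation}\label{cyclic}
\overline{\operatorname{span}}\,\{\Ran f(L)\Xi_m\colon f\in C_c^\infty(\cI),\ m\in\LL\}=\Ran\one_\cI(L).
\end{equation}
Finally, let $F_s=\chi_{\le s}\one(\Lambda\le s^2)$, and let $L^s(k)$ be the compression of $L(k)$ to $\Ran F_s$. It is a matrix of size at most $Chs^5$ and a quadratic polynomial in $k$.

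\section{On confinement for the dual family}
Let $G(z)=(L(k)-z)^{-1}$. For $\lambda\ge0$ and $R\ge\max(h,\lambda^2)$, we say that $\sC(\lambda,R)$ holds if
$$
\|\chi_mG(E\pm ie^{-\lambda})\chi_{m'}\|\le R^4e^{\lambda-|m-m'|/R}\qquad\text{for all }k\in\R,\ E\in\cI,\ m,m'\in\LL.
$$
This property becomes weaker as $R$ grows. Put
$$
w_\lambda(k)=e^{-2\lambda}\|G(E+ie^{-\lambda})\Xi_0\|_{\rm HS}^2,\qquad W(\lambda)=\sup_{E\in\cI}\int w_\lambda(k)\,dk.
$$
Note that $w_\lambda\le Ch$, and that $w_\lambda(k)=0$ for $|k|>a$. The following initial estimate is proved in Section 5.
\begin{prop}\label{initial}
There exist $\cI\ni E_F$ and $\sigma,C_0>0$ with the following property. For every $N$, if $h\ge h_0(N)$ and $0\le\lambda\le N\log h$, then $\sC(\lambda,h)$ holds and $W(\lambda)\le h^{C_0}e^{-\sigma\lambda}$.
\end{prop}
In this section, we extend it to all scales.
\begin{theorem}\label{allscales}
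For large $h$, the property $\sC(\lambda,(h+\lambda)^{50})$ holds for all $\lambda\ge0$, and $W(\lambda)\le e^{-\sqrt\lambda}$ for all $\lambda\ge h^{50}$.
\end{theorem}

\begin{lemma}\label{onescale}
Let $R\ge\max(h,\lambda^2)$. If $\|\chi_{>R}G(E+ie^{-\lambda})\chi_0\|\le R^{-4}$ for all $k$ and $E\in\cI$, then $\sC(\lambda,R)$ holds.
\end{lemma}
\begin{proof}
The norm $|Y|=\sum_me^{|m|/R}\sup_k\|\chi_mY(k)\chi_0\|$ is submultiplicative on covariant families. Let $z=E+ie^{-\lambda}$, and let $G'$ consist of the blocks of $G=G(z)$ with $|m-m'|\le2R$. Then $|G'|\le CR^3e^\lambda$ and $(L-z)G'=1+Y$, where $Y\chi_0=[V,\chi_{\le2R}]G\chi_0$. Splitting $G\chi_0$ at the radius $R$ gives
$$
|Y|\le CR^3(e^{\lambda-\gamma R}+R^{-4})\le1/2.
$$
Hence $|G|\le2|G'|\le R^4e^\lambda$. The other sign follows by taking adjoints.
\end{proof}

\begin{lemma}\label{trunc}
Assume $\sC(\lambda,R)$. Let $z=E\pm ie^{-\lambda}$, $s\ge a$, and $s'\ge s+R^3$. Then
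$$
\|(G(z)-(L^{s'}-z)^{-1})F_s\|\le e^{-R}.
$$
\end{lemma}
\begin{proof}
Let $u=G(z)\xi$ with a unit vector $\xi\in\Ran F_s$. Schur's test gives $\|\chi_{>s'}u\|\le e^{-R^2/2}$. From \eqref{agmon} with $\phi=\gamma\min((\sqrt\Lambda-s)_+,R^3)$, we get $\|\one(\sqrt\Lambda>s')u\|\le3e^{\lambda-\gamma R^3}$. It remains to use the identity $(L^{s'}-z)F_{s'}u=\xi-F_{s'}V(1-F_{s'})u$.
\end{proof}

\begin{prop}\label{step}
Let $\log h\le\mu\le\min(\mu',\lambda)$ and $\rho^{40}\lambda^2\le R\le e^{\sqrt\rho}$. Assume
$$
\sC(\mu,\rho),\qquad W(\mu)\le R^{-30},\qquad W(\mu')\le e^{-3\mu}R^{-30}.
$$
Then $\sC(\lambda,R)$ holds, and $W(\lambda)\le Ch\exp(-c\lambda/(\rho^{19}\mu'))$.
\end{prop}
\begin{proof}
Fix $E$, and put $z=E+ie^{-\lambda}$, $z_0=E+ie^{-\mu}$. Call a site $|m|\le R$ \emph{bad} for $k$ if $w_\mu(k+m_3)>R^{-20}$, and \emph{good} otherwise. By covariance, good sites satisfy
\begin{equation}\label{good}
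\|\Xi_mG(z_0)\|\le e^\mu R^{-10}.
\end{equation}

\emph{Step 1: there are at most $\rho^{17}$ bad sites.} Define $\tilde w$ in the same way as $w_\mu$, with $L$ replaced by the matrix $L^{2\rho^3}$ of size $n\le C\rho^{16}$. By Lemma \ref{trunc}, $|\sqrt{w_\mu}-\sqrt{\tilde w}|\le R^{-10}/4$. On $[-a,a]$, the function $\tilde w$ is rational of degree at most $4n$. Thus $\{\sqrt{\tilde w}>R^{-10}/2\}$ is a union of at most $4n+1$ intervals, of total length at most $16R^{-10}$. This set contains $k+m_3$ for every bad $m$. By (G1), each interval contains at most one such point.

\emph{Step 2: confinement.} Let $u=G(z)\xi$ with a unit vector $\xi\in\Ran\chi_0$. Let $S$ consist of the origin, the bad sites, and the sites $|m|>R$. Put $\phi(m)=\rho^{-2}\dist(m,S)$. We have $u=G(z_0)\xi+(z-z_0)G(z_0)u$ and, for good $m$,
$$
|z-z_0|\,\|\Xi_mG(z_0)\chi_{m'}\|\le\min\big(R^{-10},\rho^4e^{-|m-m'|/\rho}\big).
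$$
The sum of the right hand side against $e^{|m-m'|/\rho^2}$ is less than $1/4$. Using Schur's test on the good sites and $\phi=0$ on the others, we get $\|e^\phi\Xi u\|\le C\rho^7e^\lambda+\frac14\|e^\phi u\|$. By \eqref{agmon}, $\|e^\phi u\|\le C\rho^7e^\lambda$.

By Step 1, some $r\in(0,R)$ is at distance at least $d=R/(4\rho^{17})$ from $\{|m|\colon m\in S\}$. Then $\|[V,\chi_{>r}]e^{-\phi}\|\le Ce^{-d/\rho^2}$. Since $(L-z)\chi_{>r}u=[V,\chi_{>r}]u$, we obtain
\begin{equation}\label{tail}
\|\chi_{>R}u\|\le C\rho^7e^{2\lambda-d/\rho^2}\le R^{-4}.
\end{equation}
Lemma \ref{onescale} gives $\sC(\lambda,R)$.

\emph{Step 3: the Wegner estimate.} Fix $k_0\in[-a,a]$. Let $\Xi'$ be the sum of $\Xi_m(k_0)$ over the sites that are bad for $k_0$. Its rank is at most $\rho^{19}$. Put
$$
A(k)=L(k)-E-i\chi_{>R},\qquad\tilde A(k)=A(k)-i\Xi'.
$$
Suppose that $\|u\|=1$ and $\|\tilde A(k_0)u\|\le e^{-2\mu}$. Taking the imaginary part of $\<u,\tilde A(k_0)u\>$ gives $\|(\chi_{>R}+\Xi')u\|\le e^{-\mu}$, and hence $\|(L-E)u\|\le2e^{-\mu}$. By \eqref{good}, $\|\Xi u\|\le e^{-\mu}+CR^{-7}$, contradicting \eqref{agmon} with $\phi=0$. The same argument applies to the adjoint, so $\|\tilde A(k_0)^{-1}\|\le e^{2\mu}$. Let $r_0=e^{-3\mu}$. Since $k_0+M_3$ is uniformly $L(k_0)$-bounded, $\tilde A(k)^{-1}$ is analytic and bounded by $2e^{2\mu}$ in the complex disc $|k-k_0|\le20r_0$.

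The set of $k$ that have a bad site at the scale $\mu'$ has measure at most $CR^{23}W(\mu')<r_0$. Choose a real $k_1$ outside this set with $|k_1-k_0|\le r_0$. The preceding argument, now without $\Xi'$, gives $\|A(k_1)^{-1}\|\le e^{2\mu'}$.

On $\Ran\Xi'$, let $\Theta(k)=1+i\Xi'\tilde A(k)^{-1}\Xi'$. Then
$$
A^{-1}=\tilde A^{-1}-i\tilde A^{-1}\Xi'\Theta^{-1}\Xi'\tilde A^{-1},\qquad\Theta^{-1}=1-i\Xi'A^{-1}\Xi'.
$$
With $N=3\mu'\rho^{19}$, we have $|\det\Theta|\le e^N$ in the disc, $|\det\Theta(k_1)|\ge e^{-N}$, and $\|\Theta^{-1}\|\le e^N/|\det\Theta|$. We may assume $\lambda\ge100N$, since otherwise the claimed bound is trivial. Cartan's estimate \cite[Lecture 11]{Lev} gives
$$
|\{k\in[k_0-r_0,k_0+r_0]\colon|\det\Theta(k)|<e^{-\lambda/4}\}|\le Cr_0e^{-c\lambda/N}.
$$
Covering $[-a,a]$ by such intervals, we find that $\|A(k)^{-1}\|\le e^{\lambda/2}$ outside a set of measure $Ce^{-c\lambda/N}$. For $u$ as in Step 2, the vector $Au=\xi+ie^{-\lambda}u-i\chi_{>R}u$ has norm at most $3$, by \eqref{tail}. Thus $w_\lambda\le Che^{-\lambda}$ outside the exceptional set, and $w_\lambda\le Ch$ on it.
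\end{proof}

\begin{proof}[Proof of Theorem \ref{allscales}]
Let $R=(h+\lambda)^{50}$. Suppose first that $\lambda\le h^{10^6}$, so that $R$ is bounded by a fixed power of $h$. Take $\rho=h$, $\mu=N_1\log h$, and $\mu'=N_2\log h$. By Proposition \ref{initial}, the three assumptions displayed in Proposition \ref{step} hold for suitable constants $N_1<N_2$. For $\lambda\le\mu$, use Proposition \ref{initial} directly. For $\lambda\ge\mu$, we get $\sC(\lambda,R)$ and $W(\lambda)\le Che^{-c\lambda/h^{20}}$, which suffices.

For $\lambda>h^{10^6}$, take $\mu=\lambda^{1/10^4}\ge h^{100}$, $\mu'=\mu^3$, and $\rho=(h+\mu)^{50}$. Since $\mu'\le\lambda/2$, we may assume inductively that the theorem holds at $\mu$ and $\mu'$. Then Proposition \ref{step} applies, and $\rho^{19}\mu'\le\lambda^{1/10}$ closes the induction.
\end{proof}

\section{From confinement to strong ballistic transport}
In this section, we deduce Theorem \ref{main} from Theorem \ref{allscales}. Fix a compact interval $\cJ\subset\cI$ and a real $f_1\in C_c^\infty(\cI)$ equal to $1$ near $\cJ$. Let
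$$
J=L'(k)=2(k+M_3),\qquad Q_t(k)=\frac1t\int_0^te^{isL}Je^{-isL}\,ds.
$$
The operators $\Pi\one_\cI(L)$ are uniformly bounded. Since $\cJ$ and $\supp(1-f_1)$ are separated, and $1/\omega$ agrees away from $0$ with the Fourier transform of an integrable function,
\begin{equation}\label{sep}
\Big\|(1-f_1(L))\int_0^te^{isL}\Pi e^{-isL}ds\ \one_\cJ(L)\Big\|\le C.
\end{equation}

For $T\ge h$, the symbol $\cP$ denotes any quantity bounded by $C(h+\log T)^{C'}$ with an absolute exponent $C'$. Let $R=(h+2\log T)^{50}$ and $\|g\|_T=\max_{j\le4}T^{-j}\|g^{(j)}\|_\infty$. A smooth $g$ with $\supp g\subset\supp f_1$ has an extension $\tilde g$, supported in $\supp g\times\{|\operatorname{Im}z|\le1/T\}$, with $|\bar\partial\tilde g|\le C\|g\|_TT^4|\operatorname{Im}z|^3$. We use the Helffer--Sj\"ostrand formula
\begin{equation}\label{HSf}
g(L)=\frac1\pi\int\bar\partial\tilde g(z)\,G(z)\,d^2z.
\end{equation}
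Apply Lemma \ref{trunc} for $|\operatorname{Im}z|\ge T^{-2}$ and the trivial resolvent bound otherwise. This gives
\begin{equation}\label{func}
\|(g(L)-g(L^{s'}))F_s\|\le C\|g\|_TT^{-2},\qquad s\ge a,\quad s'\ge s+R^3.
\end{equation}
Our finite model at time $T$ is $K(k)=L^{h+2R^3}(k)$, $|k|\le h$, a matrix of size $n\le\cP$. By Rellich's theorem, $K=\sum_jE_j(k)P_j(k)$ with distinct analytic functions $E_j$ and analytic orthogonal projections $P_j$.

\begin{lemma}\label{bezout}
We have $\sum_j\int_{-h}^h(\|P_j'\|+|E_j''|)\,dk\le\cP$. Each set $\{|E_j'|<\delta\}$ is a union of at most $\cP$ intervals.
\end{lemma}
\begin{proof}
The product $q(k,x)=\prod_j(x-E_j(k))$ is the square-free part of the characteristic polynomial, and so is a polynomial of degree at most $2n$. Let $q_1(k,x,y)=(q(k,x)-q(k,y))/(x-y)$. Then
$$
E_j'=-\frac{\partial_kq(k,E_j)}{\partial_xq(k,E_j)},\qquad P_j=\frac{q_1(k,K,E_j)}{\partial_xq(k,E_j)}.
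$$
Thus $E_j'$, and the real and imaginary parts of the entries of $P_j$, are rational functions of $(k,E_j)$ of degree at most $4n$. Apply B\'ezout's theorem on the irreducible curve containing the graph of $E_j$. Each of these functions is either constant or takes every value at most $8n^2$ times. Its total variation is therefore at most $8n^2$ times its oscillation. Finally, $\|P_j\|=1$ and $|E_j'|\le\|K'\|\le\cP$.
\end{proof}

\subsection{Existence of the asymptotic velocity}
\begin{lemma}\label{diag}
There is a function $e_T(k)$ with $\|e_T\|_{L^2(-h,h)}\le\cP T^{-1/2}$ such that, for all $t\in[T,2T]$ and all smooth $g$ supported in $\cJ$,
$$
\Big\|\Big(Q_tg(L)-\sum_jg(E_j)E_j'P_j\Big)F_h\Big\|\le\|g\|_T\,e_T(k).
$$
\end{lemma}
\begin{proof}
Let $\|g\|_T=1$. By \eqref{sep}, we may insert $f_1(L)$ to the left of $Q_t$. The integrand becomes $g_2(L)Jg_1(L)F_h$, where $g_1(x)=e^{-isx}g(x)$ and $g_2(x)=e^{isx}f_1(x)$ satisfy $\|g_i\|_T\le C$. Use \eqref{func} to replace first $g_1(L)$ by $g_1(L^{h+R^3})$, then $g_2(L)$ by $g_2(K)$, and then $g_1(L^{h+R^3})$ by $g_1(K)$. The total error is at most $\cP T^{-2}$.

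Differentiating $KP_j=E_jP_j$ gives
$$
P_jJP_j=E_j'P_j,\qquad P_iJP_j=(E_j-E_i)P_iP_j'\quad(i\ne j).
$$
The factor $E_j-E_i$ cancels the small denominator produced by time averaging. The off-diagonal terms therefore contribute at most $\cP\min(1,T^{-1}\sum_j\|P_j'\|)$. By Lemma \ref{bezout}, the square of this function has integral at most $\cP/T$.
\end{proof}

Put $e_T^*=3\sum_{j\ge0}e_{2^jT}$, so that $\|e_T^*\|_{L^2}\le\cP T^{-1/2}$. The lemma shows that $Q_tg(L)F_h$ converges for almost every $k\in[-h,h]$. Now use covariance, \eqref{cyclic}, and an exhaustion of $\cI$ by intervals $\cJ$. For almost every $k\in\R$, the strong limit $Q(k)$ of $Q_t\one_\cI(L)$ exists. It commutes with $e^{isL}$. Hence it is also the limit of $\one_\cI(L)Q_t\one_\cI(L)$, and is self-adjoint. Dominated convergence gives strong convergence of the direct integrals. Moreover,
\begin{align}
\|(Q-Q_T)g(L)F_h\|&\le\|g\|_T\,e_T^*(k),\label{rate}\\
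\Big\|\Big(Qg(L)-\sum_jg(E_j)E_j'P_j\Big)F_h\Big\|&\le\|g\|_T\,e_T^*(k).\label{rate2}
\end{align}

\subsection{Absolute continuity}
In this subsection and the next, $B$ is fixed and $T\to\infty$. Fix a real smooth $f$ supported in $\cJ$ and a unit vector $\xi\in\Ran\chi_0\one(\Lambda\le a^2)$. Let
$$
\nu(S)=\int_{-a}^a\|\one_S(L)f(L)\xi\|^2\,dk,
$$
and define $\nu_T$ in the same way with $K$ in place of $L$. By \eqref{func}, the integrals of a function $g$ against these measures differ by at most $C\|g\|_TT^{-2}$.

Let $\delta=T^{-1/4}$. By the Wegner estimate of Theorem \ref{allscales}, intervals of length $C\delta$ have $\nu$-measure at most $Ce^{-c\sqrt{\log T}}$. Comparison using a bump function gives the same bound for $\nu_T$.

The measure $\nu_T$ is the sum of the images of $f(E_j)^2\|P_j\xi\|^2dk$ under the maps $E_j$. Split it into a \emph{slow} part, where $|E_j'|<\delta$, and a \emph{fast} part. By Lemma \ref{bezout}, the slow part is carried by $\cP$ intervals of length at most $2a\delta$. Its mass is therefore
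$$
\sigma_T\le\cP e^{-c\sqrt{\log T}}.
$$
On each monotone piece, the fast part has density $f^2\|P_j\xi\|^2/|E_j'|$. By the same lemma, its full density has total variation at most $\cP\delta^{-2}$.

Let $\varphi_T(x)=T\varphi(Tx)$ be a smooth compactly supported mollifier. The preceding bounds give
$$
\|\nu*\varphi_T-\nu*\varphi_{2T}\|_{L^1}\le C/T+2\sigma_T+\cP T^{-1/2}.
$$
This is summable over dyadic $T$. Hence $\nu$ is absolutely continuous.

The absolutely continuous subspace of $\int^\oplus L(k)\,dk$ is invariant under the covariance transformations and under multiplication by bounded functions of $k$. Together with \eqref{cyclic}, this proves Theorem \ref{main}(1).

\subsection{The kernel of $Q$}
Let $\theta_T(k)$ be the maximum of $|E_i'-E_j'|$ over the pairs with $|E_i-E_j|\le2/T$. For $y=E_i-E_j$, integration by parts gives
$$
\int_{-a}^a\one(|y|\le2/T)\,y'^2\,dk\le\frac2T\Big(2\sup|y'|+\int_{-a}^a|y''|\,dk\Big).
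$$
Thus $\|\theta_T\|_{L^2(-a,a)}\le\cP T^{-1/2}$.

Take a smooth partition of unity $\{g_\alpha\}$ on $\R$ by translates of one non-negative function, with supports of length $2/T$ and $\|g_\alpha\|_T\le C$. Fix $k$. Whenever $\supp g_\alpha$ contains a fast eigenvalue, let $s_\alpha$ be the slope of one such eigenvalue. Summing over these $\alpha$, put $g=f\sum g_\alpha/s_\alpha$. Then $\|g\|_T\le C/\delta$, and
$$
|g(E_j)E_j'-f(E_j)|\le\begin{cases}C\theta_T/\delta,&E_j\text{ fast},\\2|f(E_j)|,&E_j\text{ slow}.\end{cases}
$$
By \eqref{func} and \eqref{rate2}, we get
$$
\dist(f(L)\xi,\Ran Q(k))\le\frac{C(e_T^*+\theta_T)}\delta+2\Big(\sum_{\rm slow}f(E_j)^2\|P_j\xi\|^2\Big)^{1/2}+\frac C{T^2}.
$$
The $L^2(-a,a)$ norm of the right hand side is at most $\cP T^{-1/4}+2\sqrt{\sigma_T}$, which tends to zero. By covariance and \eqref{cyclic}, $\Ran Q(k)$ is dense in $\Ran\one_\cI(L(k))$ for almost every $k$. Hence $\ker Q=\{0\}$.

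\subsection{Motion across the field}
We have $2B\Pi_2=i[L,\hat p_1]$ and $\hat p_1=\Pi_1-M_1$. With $g(x)=e^{-itx}f_1(x)$, it follows that
$$
\Big\|f_1(L)\int_0^te^{isL}2\Pi_2e^{-isL}ds\,f_1(L)\Big\|\le Ch\big(1+\|[M_1,g(L)]\|+\|[M_1,f_1(L)]\|\big).
$$
Here the evolution preserves the domain of $M_1$, because $[V,M_1]$ is bounded.

Take $T=\max(h,t)$ and estimate the commutators by Schur's test. The blocks with $|m-m'|\le R^3$ contribute at most $CR^{12}$. For the other blocks, use \eqref{HSf} and Theorem \ref{allscales}. The region $|\operatorname{Im}z|\ge T^{-2}$ contributes at most $C$, and the remaining region contributes at most
$$
C\int_0^{T^{-2}}T^4y^2\,(h+\log(1/y))^{C'}dy\le\cP T^{-2}.
$$
Both commutators are thus bounded by $\cP$. The same argument applies to $\Pi_1$. With \eqref{sep}, this proves Theorem \ref{main}(3). In particular, the transverse velocity vanishes, which completes the proof of part (2).\qed

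\section{Closed orbits: the initial scale and the classical limit}
\subsection{Symbols}
A \emph{symbol of order $r$} is a smooth operator-valued function $s(p)$ with compact support which, with all its derivatives, maps $\<M\>^{-t}\ell^2(\LL)$ boundedly to $\<M\>^{r-t}\ell^2(\LL)$ for every $t$. Symbols may depend smoothly on $k$ and the energy, and polynomially on $B$. Locally, $\hh$ has order $2$, its derivatives have order $1$, and its resolvent and reduced resolvent have order $-2$. The projection $P$ has every order.

Let $\Op$ be the Weyl quantization with parameter $B$. We use three standard facts \cite{DS,Zw}.
\begin{enumerate}
\item[(S1)] Symbols of order $0$ have uniformly bounded quantizations.
\item[(S2)] If $s\ge0$ is scalar, then $\Op(s)\ge-CB$.
\item[(S3)] If $s$ has order $0$ and vanishes on the discs $\{|p+m_\perp|<2a\}$, $m\in S$, then the product of $\Op(s)$ and $\sum_{m\in S}\Xi_m$, in either order, is $O(B^\infty)$. Here $s$ may also be constant outside a compact set.
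\end{enumerate}
Since $L=\Op(\hh)$ and $\hh$ is quadratic, we have the exact formula
\begin{equation}\label{moyal}
L\Op(s)=\Op\Big(\hh s+\frac{iB}2\{\hh,s\}-\frac{B^2}4\Delta_ps\Big),\qquad\{s,s'\}=\partial_1s\,\partial_2s'-\partial_2s\,\partial_1s'.
\end{equation}
The formula for $\Op(s)L$ has $s\hh$ and $\{s,\hh\}$ instead. The identities below hold on Schwartz vectors and extend to the domain of $L$ by continuity, as forms where necessary.

Suppose that $s$ has order $1$ and that its support misses the section of $\cF_{E_0}$ at height $k_0$. Divide $s$ by $\hh-z$ and iterate \eqref{moyal}. For $(k,\operatorname{Re}z)$ near $(k_0,E_0)$, $|\operatorname{Im}z|\le1$, and every $N$, this gives
\begin{equation}\label{divide}
\Op(s)=A(z)(L-z)+O(B^N)=(L-z)A'(z)+O(B^N).
\end{equation}
The operators $A,A'$ are holomorphic in $z$ and have symbols of order $0$ supported in $\supp s$. By \eqref{HSf}, it follows that $\Op(s)f(L)=O(B^\infty)$ for smooth $f$ supported near $E_0$.

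\subsection{Averaging along an orbit}
Let $\cO$ be a compact component of the section at $(k_0,E_0)$. Sections are real analytic sets, and so are locally connected. We can therefore choose $0\le\zeta\le1$ in $C_c^\infty(\R^2)$, equal to $1$ near $\cO$, whose support misses the rest of the section. Formula \eqref{divide} applies to the commutator $[L,\Op(\zeta)]=iB\Op(\{\hh,\zeta\})$.

We write $Y\equiv Y'$ if
$$
Y-Y'=(L-E)A+A'(L-E)+h[L,A'']
$$
with uniformly bounded $A,A',A''$.
\begin{lemma}\label{average}
The following hold for $(k,E)$ in a neighborhood of $(k_0,E_0)$.
\begin{enumerate}
\item[(a)] If $\cO$ is a regular orbit, there are smooth functions $u_j(k,E)$, with $u_0=\bar u$, such that for every $N$
$$
J\Op(\zeta)\equiv\sum_{j<N}B^ju_j\Op(\zeta)+O(B^N).
$$
\item[(b)] If $\cO$ has exactly one point of tangency, there is a smooth real function $v$, of one sign and bounded away from zero on $\supp\zeta$, such that
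$$
J\Op(\zeta)\equiv\Op(v\zeta)+O(B).
$$
Moreover, $\bar u\ne0$ on all regular orbits near $\cO$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $s$ have order $1$ and be supported in $\supp\zeta$. Suppose that $\Tr(Ps)=(\eps-E)s_0$ near $\cO$, with smooth $s_0$. There, with $\mathsf r=(\hh-E)^{-1}(1-P)$, we have
$$
s=(\hh-E)(\mathsf rs+s_0P)+Ps\,\mathsf r\,(\hh-E).
$$
Away from $\cO$, we can divide by $\hh-E$. A partition of unity and \eqref{moyal} give
\begin{equation}\label{reduce}
\Op(s)\equiv B\Op(s_1),
\end{equation}
where $s_1$ has order $0$ and is supported in $\supp\zeta$.

Next, let $\alpha$ be a scalar function supported near $\cO$. By \eqref{moyal},
$$
ih[L,\Op(\alpha P)]=\Op(s_\alpha),\qquad s_\alpha=\tfrac12\big(\{\alpha P,\hh\}-\{\hh,\alpha P\}\big).
$$
Differentiating $\hh P=\eps P$ shows that
$$
P\,\partial_iP\,\partial_j\hh\,P=P\,\partial_iP\,(\eps-\hh)\,\partial_jP\,P=P\,\partial_i\hh\,\partial_jP\,P.
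$$
Hence the terms with derivatives of $P$ cancel in $\Tr(Ps_\alpha)$, and $\Tr(Ps_\alpha)=\{\alpha,\eps\}$. This is the derivative of $\alpha$ along the classical flow.

(a) The orbit depends smoothly on $(k,E)$. Given $s$, let $\bar s$ be the time average of $\Tr(Ps)$ over it. Solve $\{\alpha,\eps\}=\Tr(Ps)-\bar s$ on the orbit, and extend $\alpha$ smoothly. Since $\nabla_p\eps\ne0$, a function that vanishes on the orbit is divisible by $\eps-E$. Thus \eqref{reduce} applies to $s-\bar s\zeta-s_\alpha$, and
$$
\Op(s)\equiv\bar s\Op(\zeta)+B\Op(s_1).
$$
Start with $s=J\zeta$, for which $\Tr(Ps)=\partial_k\eps$ near $\cO$, and iterate.

(b) Let $\kappa_*$ be the point of tangency. Then $\partial_k\eps(\kappa_*)\ne0$. The set $\cO\setminus\{\kappa_*\}$ is a one-dimensional manifold without compact components, and the vector field does not vanish on it. Every trajectory in $\cO$ therefore tends to $\kappa_*$, and the flow on $\cO$ is uniquely ergodic.

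For large $T_0$, it follows that the average $v$ of $\partial_k\eps$ over the time interval $[0,T_0]$ has one sign near $\cO$, also for $k$ near $k_0$. If $\Phi_t$ denotes the flow, then near $\cO$
$$
\partial_k\eps-v=\{\alpha,\eps\},\qquad\alpha=-\int_0^{T_0}(1-t/T_0)\,\partial_k\eps\circ\Phi_t\,dt.
$$
This proves the last claim. Extend $v$ to $\supp\zeta$, keeping its sign, and cut off $\alpha$. Then apply \eqref{reduce} to $J\zeta-v\zeta-s_\alpha$, with $s_0=0$.
\end{proof}

\subsection{Proof of Proposition \ref{initial}}
Fix $k_0\in[-a,a]$. Finitely many components $\cO_j$, $j\ge1$, of the section of $\cF$ meet the disc $|p|\le3a$. Choose cutoffs $\zeta_j$ for them as above, with disjoint supports. Let $\beta$ be supported in that disc and equal to $1$ for $|p|\le2a$. Put
$$
\zeta_0=\beta\Big(1-\sum_{j\ge1}\zeta_j\Big),\qquad\zeta_*=\sum_{j\ge0}\zeta_j,\qquad Z_j=\Op(\zeta_j),\qquad Z=\Op(\zeta_*).
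$$
Then $\zeta_*=1$ for $|p|\le2a$, and \eqref{divide} applies to $Z_0$, $[L,Z_j]$, and $[L,Z]$.

For a regular $\cO_j$, analyticity and (G3) give $\partial_k^q\bar u(k_0,E_F)\ne0$ for some $q\ge0$. Choose a rectangle about $(k_0,E_F)$ on which these derivatives stay away from zero, and on which \eqref{divide} and Lemma \ref{average} hold. By (G2), that lemma covers every $\cO_j$. Finitely many rectangles cover $[-a,a]\times\{E_F\}$, and we choose $\cI$ inside all their energy intervals. This choice does not depend on $N$. By periodicity, all components of all sections at energies in $\cI$ are bounded.

Let $\eta=e^{-\lambda}\ge h^{-N}$, $z=E+i\eta$, and $G=G(z)$. We use \eqref{divide} and Lemma \ref{average} to an order much larger than $N$. Errors bounded by arbitrarily high powers of $B$ will be called negligible.

\emph{Confinement.} By \eqref{divide},
$$
GZ=ZG-G[L,Z]G=(Z-A')G
$$
up to a negligible error. The symbol of $Z-A'$ has fixed compact support, and $(1-Z)\Xi_0$ is negligible. By (S3), $\chi_{>R_0}\Xi G\Xi_0$ is negligible for a fixed $R_0$. By covariance, the same holds around every site.

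Let $G^+=(L+a^2\Xi-z)^{-1}$. Lemma \ref{weights} gives $\|e^\phi G^+e^{-\phi}\|\le1$, and
$$
G=G^++a^2G^+\Xi G^++a^4G^+(\Xi G\Xi)G^+.
$$
Thus $\|\chi_{>h}G\chi_0\|$ is at most $Ce^{-\gamma h/3}/\eta$ plus a negligible term. Lemma \ref{onescale} gives $\sC(\lambda,h)$.

\emph{The Wegner estimate.} We may assume $\eta\le h^{-200}$, since otherwise $W\le Ch$ suffices. Work in one rectangle and fix $E$. Let $S$ be the set of $k$ with $\|G\Xi_0\|\ge\eta^{-1/2}$. Outside $S$, we have $w_\lambda\le Ch\eta$.

For $k\in S$, choose a unit vector $\xi\in\Ran\Xi_0$ that realizes the norm, and let $u=G\xi/\|G\xi\|$. Then $\|(L-E)u\|\le2\sqrt\eta$. By Lemma \ref{trunc}, $\|(1-F)u\|\le e^{-h}$, where $F=F_{2h^3}$ has rank $n\le Ch^{16}$. The vector
$$
(1-Z)G\xi=G(1-Z)\xi-G[L,Z]G\xi
$$
is negligible, by the first form of \eqref{divide} and (S3). Also, $\|Z_0u\|\le C\sqrt\eta$. Hence $\<u,Z_ju\>\ge c$ for some $j\ge1$. Split $S$ according to this $j$.

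Operators that are $\equiv0$ have expectation $O(h\sqrt\eta)$ in the state $u$. We claim that
\begin{equation}\label{current}
|\<u,JZ_ju\>|\ge c\eta^{1/8}
\end{equation}
outside a set of $k$ of measure $C\eta^c$, with an exponent independent of $N$. In case (b) of Lemma \ref{average}, this follows from (S2), with no exceptional set. In case (a), for small $B$, the $q$th derivative of $\operatorname{Re}\sum_iB^iu_i$ is bounded away from zero. The set where this function has modulus at most $\eta^{1/8}$ therefore has measure at most $C\eta^{1/(8q)}$, and is empty if $q=0$. This proves the claim.

Suppose that the remaining set contains points $k_1,\dots,k_{2n+1}$ at mutual distances at least $\eta^{1/4}$. Let $\psi_i$ be the corresponding vectors $u$, and consider the matrix
$$
\mathcal G_{il}=\<\psi_i,Z_j(k_i+k_l+2M_3)\psi_l\>.
$$
Its diagonal entries satisfy \eqref{current}. By \eqref{divide} for $[L,Z_j]$, we have $\|(L(k_i)-E)Z_j\psi_i\|\le C\sqrt\eta$. Therefore
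$$
(k_l-k_i)\mathcal G_{il}=\<\psi_i,Z_j(L(k_l)-L(k_i))\psi_l\>=O(\sqrt\eta),
$$
so the off-diagonal entries are $O(\eta^{1/4})$. Replacing $\psi_i$ by $F\psi_i$ in the first argument changes each entry by $O(e^{-h})$. The resulting matrix is strictly diagonally dominant. However, it is a sum of two matrices of rank at most $n$, a contradiction.

The remaining set thus has measure at most $4n\eta^{1/4}$. Altogether,
$$
W(\lambda)\le Ch\,(\eta+\eta^c+h^{16}\eta^{1/4}),
$$
which proves the proposition and completes the proof of Theorem \ref{main}.\qed

\subsection{Proof of Theorem \ref{main2}}
Let $\varphi_p\in L^2(\R)$ be the normalized coherent state centered at $p$, and put $\xi_p=\delta_0\otimes\varphi_p$. The projections onto $\varphi_p$ integrate to $2\pi B$, so \eqref{trace} becomes
\begin{equation}\label{coherent}
\tau(f(H)g(Q))=\frac1{(2\pi)^3}\int_{\R^3}\<\xi_p,g(Q(k))f(L(k))\xi_p\>\,dp\,dk.
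\end{equation}
In the state $\varphi_p$, the oscillator index has the Poisson distribution with mean $|p|^2/2B$. Hence, uniformly in $B$,
$$
\|\one_\cI(L)\xi_p\|^2\le C\|(D+1)^{-1}\xi_p\|^2\le C(1+|\kappa|)^{-4}.
$$
Since $\|Q\|\le C$, we may assume that $f$ is smooth and $g$ is a polynomial. Choose $\cJ\supset\supp f$ and $f_1$ as in Section 4.

Take $T=h^{C_1}$, with $C_1\ge2$ so large that $\|e_T^*\|_{L^2}\to0$ as $B\to0$. Every sequence $B\to0$ has a subsequence along which $e_T^*\to0$ almost everywhere. By dominated convergence, it suffices to find the limit of the integrand in \eqref{coherent} along such a subsequence, for almost every $\kappa=(p,k)$.

For $x$ in the domain of $\hh(\kappa)$, we have $(L-\hh(\kappa))(x\otimes\varphi_p)=O(\sqrt B)$. The resolvent identity and the Stone--Weierstrass theorem give
\begin{equation}\label{packet}
\psi:=f(L)\xi_p=(f(\hh(\kappa))\delta_0)\otimes\varphi_p+o(1).
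\end{equation}
Only $\kappa$ with $E=\eps(\kappa)\in\supp f$ matter. Almost every such $\kappa$ lies on a regular orbit. Indeed, the analytic map $\kappa\mapsto(\eps,k)$ is a submersion almost everywhere, and its critical values form a null set.

Let $\zeta$ be a cutoff for the orbit of $\kappa$, and now put $Z=\Op(\zeta)$. Let $f_2$ be smooth and supported near $E$, with $f_2(E)=1$, and put $\psi'=f_2(L)\psi$. Formula \eqref{packet}, applied also to other functions of $L$, shows that
$$
\psi'-\psi\to0,\qquad(L-E)\psi'\to0,\qquad(1-Z)\psi'\to0.
$$
Since $[L,Z]f_2(L)=O(B^\infty)$, we have $(1-Z)e^{-isL}\psi'\to0$ uniformly for $0\le s\le T$. As $f_1(L)J$ is bounded, we can replace $J$ by $JZ$ in $f_1(L)Q_T\psi'$.

Apply Lemma \ref{average}(a) with $N=1$, and write $(L-E)A=A(L-E)+[L,A]$. The terms with $L-E$ on the right tend to zero, and the commutators have time average $O(h/T)$. Together with \eqref{sep}, this gives $Q_T\psi=\bar u(\kappa)\psi+o(1)$. Since $(1-F_h)\xi_p\to0$, the estimate \eqref{rate} now yields
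$$
Q\psi=\bar u(\kappa)\psi+o(1).
$$
The integrand in \eqref{coherent} therefore tends to $f(\eps)g(\bar u)\<\delta_0,P(\kappa)\delta_0\>$. It remains to note that $\sum_m\<\delta_0,P(\kappa+m)\delta_0\>=\Tr P(\kappa)=1$.\qed

\section{Appendix}
\begin{proof}[Proof of Proposition \ref{generic}]
Condition (G1) holds almost everywhere by the Borel--Cantelli lemma.

By Sard's theorem, for almost every $b$, both $\pm b$ are regular values of the Gauss map of $\cF$. The points of tangency then belong to a fixed countable collection of smooth local branches $\kappa_i(b)$. Consider the function $(\kappa_i(b)-\kappa_j(b))\cdot b$ on the set where $\kappa_i\ne\kappa_j$. Since $d\kappa_i$ and $d\kappa_j$ take values in $b^\perp$, its spherical gradient at a zero is $\kappa_i-\kappa_j\ne0$. Its zero set is therefore null, which gives (G2).

Suppose that a closed direction satisfies (G1) and (G2), but not (G3). Let $S$ be the component of $\cF$ containing an offending orbit. The union of the regular orbits near which $\bar u$ vanishes identically is open in $S$. It is also closed, by analyticity near regular orbits and by Lemma \ref{average}(b) near the other components of sections. Hence it equals $S$.

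Thus $S$ is fibered by circles, and $k$ is a local coordinate on the connected base. The image of $S$ in $\R^3/\LL$ is compact and has no tangencies, so $S$ meets every plane $k=\mathrm{const}$ in exactly one circle. By the same compactness, $S$ is invariant under some $l\in\LL\setminus\{0\}$, and $l\cdot b\ne0$. So $S$ bounds an $l$-periodic solid tube $\Omega$.

Up to sign, the derivative in $k$ of the area of a cross-section of $\Omega$ is $\oint\partial_k\eps\,dt=0$. The area is therefore constant, and
$$
\int_{\Omega/\Z l}e^{iy\cdot\kappa}\,d\kappa=0\qquad\text{for }y=\frac{2\pi j\,b}{b\cdot l},\quad j\in\Z\setminus\{0\}.
$$
There are countably many pairs $(S,l)$. Suppose that one pair occurs for a non-null set of directions. By analyticity, the integral then vanishes on all planes $y\cdot l=2\pi j$, $j\ne0$. This makes $\Omega$ invariant under all translations parallel to $l$. Hence $\cF$ contains a straight line, contrary to regularity.
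\end{proof}

\end{document}
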